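\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cP}{{\cal P}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\add}{{\rm add}\,}
\newcommand{\Conf}{{\rm Conf}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{Braid groups and the mapping class groups\\ of cluster varieties of configurations of flags}
\author{Claude}
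\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

{\bf 1.1 Summary}.
Let $G$ be a split simple adjoint group and ${\cal B}$ its flag variety. The space $\Conf_n({\cal B})$ of $n$-tuples of flags modulo $G$ has the structure of a cluster ${\cal X}$-variety. We compute its mapping class group, also called the cluster modular group, for every $G$ of rank at least two and every $n\ge5$, and for many $G$ when $n=3,4$.

Fock and Goncharov \cite{FG} treated triples of flags of type $G_2$. By listing the seven seeds, they showed that the group is an infinite quotient of the braid group of type $G_2$. In general there are infinitely many exchange matrices and no such list is possible. We replace it by a classification of spherical objects in a triangulated category.

\vskip 3mm
{\bf 1.2 Description of the results}.

\paragraph{1.2.1 The seeds.}
Let $C$ be the Cartan matrix of $G$, and $\B_G$ its braid group, with Garside element $\Delta$. Take a word $\bi=(i_1,\dots,i_L)$ in the simple roots. Denote by $k^+$ and $k^-$ the next and the previous occurrence of the letter $i_k$, and by $v(k)$ the last occurrence of a letter $v$ before the position $k$. The seed which \cite{FG} assigns to $\bi$, with its frozen vertices deleted, has a vertex for each $k$ such that $k^+$ exists. Up to an overall sign, the $k$-th column of its exchange matrix is
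\begin{equation}\label{eps}
\varepsilon_k=e_{k^+}-e_{k^-}+\sum_{v\ne i_k}C_{v i_k}\,(e_{v(k^+)}-e_{v(k)}),
\end{equation}
where terms not indexed by vertices are omitted. The cluster structure of $\Conf_n({\cal B})$ is given by any word for $\Delta^{n-2}$ \cite{GS,SW}. Its {\it mapping class group} $\Gamma_{G,n}$ is the group of cluster transformations of this seed to itself, modulo the trivial ones. They are required to preserve the exchange matrix, including its sign.

\paragraph{1.2.2 The main theorem.}
Let $\B_{G,n}$ be the centralizer of $\Delta^n$ in $\B_G$. It is all of $\B_G$ if $n$ is even or $w_0=-1$. Rotations of the word and automorphisms of the Dynkin diagram give a homomorphism
$$\rho:\B_{G,n}\rtimes{\rm Out}(G)\lra\Gamma_{G,n}.$$
Such an action is due to Goncharov and Shen \cite{GS}. We construct it in Section 3.4 in the form that we need.

\begin{theorem}\label{main}
Let $G$ have rank at least two. Assume one of the following:

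a) $n\ge5$;

b) $n=4$ and $w_0=-1$;

c) $n=3$ and $G$ is of type $G_2$, $F_4$, $E_6$ or $E_8$.

\noindent Then $\rho$ induces an isomorphism
$$\bigl(\B_{G,n}/\la\Delta^n\ra\bigr)\rtimes{\rm Out}(G)\stackrel{\sim}{\lra}\Gamma_{G,n}.$$
\end{theorem}

\begin{corollary}
For $G$ of type $G_2$, $F_4$ or $E_8$, the mapping class group of $\Conf_3({\cal B})$ is $\B_G/\la\Delta^3\ra$. In type $G_2$ it is $\la a,b\mid (ab)^3=(ba)^3,\ (ab)^9=1\ra$.
\end{corollary}
In particular this group has torsion, so it is not the braid group itself, as was conjectured in \cite{FG}.

Fraser \cite{Fr} identified the cluster modular group of the Grassmannian ${\rm Gr}(k,rk)$ with that of $\Conf_{2r}({\cal B})$ for $PGL_k$. So we get:

\begin{corollary}\label{gr}
For $k\ge3$ and $r\ge3$, the orientation preserving cluster modular group of ${\rm Gr}(k,rk)$ is $(B_k/\la\Delta^{2r}\ra)\rtimes\Z/2$. Here $B_k$ is the braid group on $k$ strands, and $\Z/2$ reverses its Dynkin diagram.
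\end{corollary}

\paragraph{1.2.3 Earlier work.}
The groups of doubly extended type, among them the one considered in \cite{FG}, were computed by Greenberg and Kaufman \cite{GK}. Fraser \cite{Fr} computed the groups of ${\rm Gr}(3,9)$ and ${\rm Gr}(4,8)$. He also conjectured a description for general Grassmannians, with a braid action faithful modulo the center in large ambient dimension. All these computations are in finite mutation type. Casals and Gao \cite{CG} found faithful actions of $PSL_2(\Z)$ and of the mapping class group of the four-punctured sphere. Kashiwara, Kim, Oh and Park \cite{KKOP} proved faithfulness on the bosonic extension of the quantum group, which one may view as the case $n=\infty$. As far as we know, neither the kernel nor the surjectivity of $\rho$ was known for general $G$ and $n$.

Categorifications of these spaces are studied by Keller and Liu \cite{KL} and by Christ \cite{Ch}, and categories attached to positive braids by Casals and Christ \cite{CC}. We use a matrix factorization model instead, and prove its properties directly.

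\paragraph{1.2.4 The remaining cases.}
We do not determine $\Gamma_{G,4}$ in types $A_r$, $D_{2r+1}$, $E_6$, or $\Gamma_{G,3}$ in the classical types and $E_7$. Some exceptions are unavoidable. The pairs $(A_2,4)$, $(A_3,3)$ and $(B_2,3)$ have finite cluster type, while the left side in Theorem \ref{main} is infinite for them.

\paragraph{1.2.5 Proofs.}
The derived preprojective algebra has a twisted central element $z$. Matrix factorizations of $z^{n-2}$ form a $2$-Calabi--Yau category $\cC$ which categorifies $\Conf_n({\cal B})$, so that $\Gamma_{G,n}$ acts on its reachable objects. This occupies Sections 2 and 3. It adapts the modules of \cite{BIRS,GLS}, the Cohen--Macaulay dg modules of \cite{J}, and the rigid potentials of \cite{DWZ}; for folding compare \cite{De}.

The key new step is Proposition \ref{models}. It lifts every spherical object of $\cC$ to the derived category of the derived preprojective algebra. There spherical objects are classified by Hara and Wemyss \cite{HW}, and the braid action is faithful by Brav and Thomas \cite{BT}. We deduce the theorem in Section 4, and prove the proposition in Sections 5 and 6. The proof uses the homotopies of Shamash and Eisenbud \cite{Sh,E}, and the principle that a rigid object admits a grading, as in \cite{KMV}.

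\section{The derived preprojective algebra and intervals of braids}

{\bf 2.1 Notation}.
The ground field is $\C$, and $m=n-2$. Present $G$ as the folding of a simply-laced diagram $Q$ by an automorphism $\sigma$. Either $\sigma=1$, or $Q$ is $A_{2r-1}$, $D_{r+1}$ or $E_6$ and $\sigma$ has order two, or $Q=D_4$ and $\sigma$ has order three. Let $h\ge3$ be the Coxeter number of $Q$ and $*$ the involution $-w_0$. If $\sigma\ne1$, then $*\in\la\sigma\ra$.

Let $\B$ be the braid group of $Q$, with generators $b_s$. Let $H$ be the group generated by $\sigma$, and also by $*$ if $n$ is odd. Then $\B_{G,n}=\B^H$, and this group is generated by the Garside elements $\Delta_O$ of the $H$-orbits $O$ \cite{Cr}. We call its elements {\it admissible}. Words for $G$ are unfolded by replacing each letter by a block of commuting letters, forming a $\sigma$-orbit. We write $a\le c$ if $a^{-1}c$ is a positive braid.

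\paragraph{2.2 A model with a central element.}
Let ${\cal O}=\C[x,y,w]/(f)$ be the Kleinian singularity of type $Q$, graded as a ring of invariants, so that $\deg f=2h$. Let ${\cal T}$ be the dg category of its graded matrix factorizations, with grading shift $\la1\ra$ and suspension $\Sigma$. One has $\Sigma^{-2}=\la2h\ra$. The indecomposables are the $M_s\la i\ra$, $s\in Q$, and $\Sigma^{-1}M_s\cong M_{s^*}\la h\ra$. The stable endomorphism algebra of $\oplus M_s$ is the preprojective algebra $\Pi$, graded by path length in degrees $0,\dots,h-2$. We realize $\sigma$ by an automorphism of ${\cal O}$ of the same order.

Let $\cP\subset{\cal T}$ consist of the reduced indecomposable factorizations, with the Hom complexes truncated by $\tau_{\le0}$. It is a model for the derived preprojective algebra $\Lambda$ of $Q$ \cite{KY,Bo}. Twisted complexes over $\cP$ are a model for ${\rm per}\,\Lambda$. We write $P_s$ and $S_s$ for the projective and the simple modules, and $\cD\subset{\rm per}\,\Lambda$ for the objects with finite dimensional cohomology. All our categories have a graded and an ungraded version. We mean the ungraded one unless we say otherwise.

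Put $F=\Sigma^{-1}[1]$, where $[1]$ is the formal shift of twisted complexes. Over ${\cal T}$ there is a tautological closed isomorphism $z:Fp\to p$ of degree zero, and we let $F$ act on morphisms through it. The entries of $z$ lie in $\cP$. Thus $F$ is a dg automorphism of twisted complexes over $\cP$, and
$$z:F\lra{\rm id}$$
is a strict natural transformation. Composition with $z$ is injective on Hom complexes, and $z$ identifies $FP_s$ with $\tau_{\le-1}P_s$. Write $F=\nu\la h\ra[1]$. Then $\nu^2\cong{\rm id}$ and $\nu P_s\cong P_{s^*}$. We let $*$ act on our categories by $\nu$.

We use the following known facts \cite{BT,HW,MY}.

\vskip 2mm
(D1) The category $\cD$ is $2$-Calabi--Yau, with graded Serre functor $\la2\ra[2]$. Its standard heart is $\cH={\rm mod}\,\Pi$, and its Euler form $\chi$ is the Cartan form. The group $\Ext^j(S_s,S_v)$ is $\C$ if $s=v$ and $j=0,2$, or if $s,v$ are adjacent and $j=1$. Otherwise it is zero.

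(D2) The group $\B$ acts on ${\rm per}\,\Lambda$ by twist functors $\T_g$. Put $P^g_s=\T_gP_s$ and $\cH_g=\T_g\cH$. Then $P^{gb_s}_v=P^g_v$ for $v\neq s$, and there is a triangle $P_s^{gb_s}\to P_s^g\to\T_gS_s$. One has $\cH_{g\Delta}=\cH_g[1]$.

(D3) If $\cH_g=\cH_{g'}$, then $g=g'$.

(D4) If $Y\in\cD$ and $\Hom(Y,Y[j])=0$ for all $j<0$, then $Y\in\cH_g$ for some $g$.
\vskip 2mm

Since $FP_s\cong P_s^\Delta$ and $F$ permutes the twists by $*$, we have $FP^g_s\cong P_s^{\Delta g}$.

\paragraph{2.3 Intervals.}
For $a\le c$, let $\cM[a,c]$ be the category of all $M\in\cD$ such that, for every $s$,
$$\Hom(P_s^a,M[j])=0\ \ (j>0),\qquad \Hom(P_s^c,M[j])=0\ \ (j\le0).$$
It is the aisle of $\cH_a$ intersected with the right orthogonal to the aisle of $\cH_c$. Choose a word $\bi$ for $a^{-1}c$, and set
$$g_k=ab_{i_1}\cdots b_{i_k},\qquad X_k=\T_{g_{k-1}}S_{i_k}.$$
Then $\cM[g_{k-1},g_k]=\add X_k$. Every $M\in\cM[a,c]$ has a truncation triangle $M'\to M\to M''$ with $M'\in\cM[g_k,c]$ and $M''\in\cM[a,g_k]$.

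Define $V_s(a,c)\in\cM[a,c]$ by the truncation triangle $P^c_s\to P_s^a\to V_s(a,c)$. It does not change if $a$ or $c$ is multiplied on the right by $b_v$, $v\ne s$. For $M\in\cM[a,c]$ and $V=V_s(a,c)$ this triangle and (D1) give
\begin{equation}\label{proj}
\Hom(V,M[j])=\Hom(P_s^a,M[j])\ \ (j\le0),\qquad \Ext^1(V,M)=\Ext^1(M,V)=0 .
\end{equation}
The ring ${\rm End}\,V$ is a quotient of the local ring ${\rm End}\,P^a_s$, so $V$ is zero or indecomposable. We call the objects $V_s(a,c)$ the {\it projectives} of $\cM[a,c]$.

Put $V_k=V_{i_k}(a,g_k)$ and $T=\oplus_kV_k$. There are triangles $X_k\to V_k\to V_{k^-}$, where $V_{k^-}=0$ if $k^-$ does not exist. The $V_k$ are pairwise non-isomorphic, and $V_k$ is projective exactly when $k^+$ does not exist. Set
$$\la M,N\ra=\sum_{j\le0}(-1)^j\dim\Hom(M,N[j]).$$

\begin{lemma}\label{ct}
a) An object $M\in\cM[a,c]$ lies in $\add T$ if and only if $\Ext^1(T,M)=0$.

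b) The matrix $\la V_l,V_j\ra$ is invertible. Read (\ref{eps}), for the diagram $Q$, as a combination of the $V_j$, keeping the projective terms. Then $\la V_l,\varepsilon_k\ra=-\delta_{kl}$.
\end{lemma}

{\bf Proof}. a) The intervals $[a,g_k]$ are nested, so $\Ext^1(T,T)=0$ by (\ref{proj}). We claim that each $M\in\cM[a,g_l]$ has a triangle $M\to T^0\to T^1$ with $T^i\in\add T$. Take the truncation $X_l^d\to M\to M''$. By induction there is a triangle $M''\to T''^0\to T''^1$. The map $X_l^d\to V_l^d$ extends to $M$, since $\Ext^1(M'',V_l)=0$. The cone of $M\to V_l^d\oplus T''^0$ is an extension of $T''^1$ by $V^d_{l^-}$, so it lies in $\add T$. This proves the claim. If $\Ext^1(T,M)=0$, the triangle splits.

b) On the lattice with basis $X_p$, let $[X_p,X_q]$ be $\chi(X_p,X_q)$ for $p<q$, one for $p=q$, and zero for $p>q$. Identify $V_k$ with the sum of the $X_p$ such that $p\le k$ and $i_p=i_k$. By (D2),
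$$\chi(P_s^a,X_q)=\delta_{si_q}+\sum_{p<q,\ i_p=s}\chi(X_p,X_q).$$
So (\ref{proj}) gives $\la V_l,V_j\ra=[V_l,V_j]$ for $j\le l$. Both forms have symmetrization $\chi$, so they are equal. The second one is unitriangular.

Let $s=i_k$. Then $\varepsilon_k=X_k+X_{k^+}+\sum_{k<p<k^+}C_{i_ps}X_p$. For $k\le p<k^+$, the terms of index greater than $p$ add up, in $K_0(\cD)$, to the class of $\T_{g_p}S_s$. Its Euler pairing with $X_p$ is $-C_{i_ps}$, and the whole sum has class zero. Hence $[X_p,\varepsilon_k]$ is $-1$ for $p=k$, is $1$ for $p=k^+$, and is zero otherwise. Summing over $p$ gives b).

\section{A category related to $\Conf_n({\cal B})$}

{\bf 3.1 Curved complexes}.
For twisted complexes $p,p'$, let $\bH^{j,f}(p,p')$ be the space of Laurent series
$$\sum_{k\ge k_0}t^k\varphi_k,\qquad\varphi_k\in\Hom^{j-2k}(F^{f+mk}p,\,p').$$
We compose them using $F$. The elements $z$ and $t$ are central, of bidegrees $(0,1)$ and $(2,-m)$. A {\it curved complex} is an object $p\in\cD$ with a series
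$$D=D_0+tD_1+t^2D_2+\cdots\in\bH^{1,0}(p,p),\qquad D^2=tz^m.$$
Here $D_0$ is the differential of $p$, including the internal differential of $\cP$.

The commutator with $D$ makes $\bH^{\bullet,0}$ a complex. Its zeroth cohomology defines a triangulated category $\cC$. Allowing only $k\ge0$ we get a triangulated category $\cC^+$, with a functor to $\cD$ given by $t=0$. The category $\cC$ is obtained from $\cC^+$ by inverting
$$t:{\rm id}\lra K,\qquad K:=F^m[2]=\nu^m\la mh\ra[n].$$
So $[n]\cong\nu^m$ and $[2n]\cong{\rm id}$ on the ungraded category $\cC$.

Call an interval $[a,c]$ {\it short} if $c\le\Delta^ma$. If $g\le\Delta^mg$, write $\cM_g=\cM[g,\Delta^mg]$.

\begin{lemma}\label{window}
a) Let $[a,c]$ be short. Each object of $\cM[a,c]$ extends to a curved complex, uniquely up to isomorphism. The resulting functor $\cM[a,c]\to\cC$ is full, preserves triangles, and is bijective on $\Ext^1$.

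b) The projectives of $\cM_g$ become zero in $\cC$.

c) If $g$ is admissible, $\cC$ is the quotient of $\cM_g$ by the maps factoring through projectives.
\end{lemma}

{\bf Proof}. a) Let $M,N\in\cM[a,c]$ and $k\ge1$. Then $F^{mk}M$ lies in the aisle of $\cH_c$. So $\Hom(F^{mk}M,N[j])=0$ for $j\le0$, and dually $\Hom(F^{-mk}M,N[j])=0$ for $j\ge2$. The first vanishing kills the obstructions to the existence and uniqueness of the $D_k$. Together they show that, in the total degrees $0,1,2$, only $t^0$ contributes to the $t$-adic spectral sequence of $\bH^{\bullet,0}(M,N)$. This gives a).

b) Put $c=\Delta^mg$, so that $F^mP_s^g\cong P_s^c$. By the triangle defining $V_s(g,c)$, the map $z^m:P^c_s\to P^g_s$ is the truncation map composed with an endomorphism of $P^c_s$. This endomorphism has finite dimensional cone. So it is not nilpotent, and hence is invertible. Therefore $V_s(g,c)$ is the cone of $z^m$. Its curved structure is the factorization $z^m\cdot t$, which is contractible once $t$ is inverted.

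c) Any $M\in\cM_g$ has a triangle $M'\to V\to M$ in $\cM_g$ with $V$ projective: choose $V\to M$ surjective on the zeroth cohomology for $\cH_g$. So the essential image of $\cM_g$ is closed under $[-1]$, hence under $[1]$. By a) it is closed under extensions.

It contains $\cH_g$, and $\cH_g$ generates $\cC^+$. Indeed, the map from $p$ to its top cohomology extends to $\cC^+$: the obstructions are maps of negative degree, since $\nu^m\cH_g=\cH_g$. So the functor is essentially surjective. Finally, a map $N\to M$ vanishes in $\cC$ exactly when its image in $\Ext^1(N,M')$ does, that is, when it factors through $V$. The lemma is proved.

\vskip 2mm
Thus $\cC$ is Hom-finite, Krull--Schmidt and $2$-Calabi--Yau, with graded Serre functor $\la2\ra[2]$. For an admissible $g$ and a word $\bi$ for $\Delta^m$, denote by $T_{g,\bi}$ the image of the object $T$ of the interval $[g,g\Delta^m]$. By Lemma \ref{ct} it is a cluster tilting object.

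\paragraph{3.2 Absence of loops and two-cycles.}
Let $T$ be a $\sigma$-stable cluster tilting object and $\theta\in\la\sigma\ra$. A {\it $\theta$-trace} is a family of linear forms ${\rm tr}$ on $\Hom(X,\theta X)$, $X\in\add T$, such that
$${\rm tr}(\varphi\psi)={\rm tr}(\theta(\psi)\varphi)\quad\mbox{for all }\ \psi:X\to Y,\ \ \varphi:Y\to\theta X.$$
By Serre duality, this is the same as a natural transformation $\theta\to[2]$ on $\add T$. Call $T$ {\it tight} if all $\theta$-traces vanish on the radical.

\begin{lemma}\label{tight}
a) The objects $T_{g,\bi}$, for unfolded words $\bi$, are tight.

b) In the quiver of a tight object, no path of length one or two has both ends in one $\sigma$-orbit.

c) Mutation at all vertices of an orbit preserves tightness.

\noindent The same holds for all words with $\sigma$ replaced by the identity.
\end{lemma}

{\bf Proof}. a) Work in $\cM_g$. Let $\varphi:V_k\to\theta V_k=V_{k'}$ be radical. It kills $X_k$. Indeed, if $k'\neq k$ we may order their common block so that $k'<k$, and if $k'=k$ then $\varphi$ induces a nilpotent scalar on $X_k$. So $\varphi=\varphi'\pi$ with $\pi:V_k\to V_{k^-}$. Its trace is that of the radical map $\theta(\pi)\varphi':V_{k^-}\to\theta V_{k^-}$, and we conclude by induction.

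b) Write the ends as $k$ and $\theta k$, with $\theta=1$ if they coincide. If $\theta\ne1$, the orbit of $k$ is free. The coefficient of an arrow $k\to\theta k$, added to its $\theta$-translates, is a $\theta$-trace not vanishing on this arrow. So there are no arrows inside orbits.

Now the two exchange triangles at a vertex give a projective presentation of the radical of its projective module, and neither term involves its orbit. So no minimal relation joins two vertices of an orbit, and paths of length two between them are independent modulo the cube of the radical. Take the coefficient of such a path $\varphi\psi$, and add all its images under the rotation $\varphi\psi\mapsto\theta(\psi)\varphi$. This is a $\theta$-trace which does not vanish on $\varphi\psi$.

c) Let $T=\bar T\oplus U$ and $T'=\bar T\oplus U^*$, where $U=\oplus U_i$ is the orbit. By b) there are exchange triangles $U_i^*\to E_i\to U_i$ with $E_i\in\add\bar T$. Let $\xi:\theta\to[2]$ be natural on $\add T'$. Complete $(\xi_{U_i^*},\xi_{E_i})$ to a morphism of triangles; this defines $\xi_{U_i}$.

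Naturality holds for maps $\bar T\to U_i$, since they factor through $E_i$. For a map $U_i\to\bar T$, the defect of naturality vanishes on $\theta E_i$. So it comes from $\Ext^1(\theta U_i^*,\bar T)=0$. Radical maps $U\to U$ factor through $\bar T$. Hence $\xi$ is natural on $\add T$, and the corresponding trace vanishes on the radical of $\add\bar T$.

Finally, modulo maps factoring through $\bar T$, the spaces $\Hom(U_i^*,U_j^*)$ and $\Hom(U_j,U_i)$ both have dimension $\dim\Ext^1(U_i^*,U_j)$. So radical maps $U^*\to U^*$ factor through $\bar T$ as well, and their traces vanish. The lemma is proved.

\paragraph{3.3 The action of the mapping class group.}
We recall the standard results on a Hom-finite $2$-Calabi--Yau category in which mutations of a cluster tilting object never produce loops or two-cycles.
\begin{itemize}
\item Mutation of objects induces mutation of quivers \cite{BIRS}.
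\item If $\bar T\oplus U$ is cluster tilting, $U,U'$ are indecomposable, $\bar T\oplus U'$ is rigid and $\Ext^1(U,U')\ne0$, then $U'$ is the mutation of $U$ \cite{IY,AIR}.
\item A rigid object is determined by its index \cite{DK}.
\item The $g$-vector of a cluster variable is the index of its object $Z$. Its $F$-polynomial is the generating function of submodules of $\Ext^1(T,Z)$, so its top monomial records the dimension vector of this module \cite{Pa,FK}.
\end{itemize}
Also, a cluster transformation is trivial exactly when its matrix of $g$-vectors is the identity \cite{Na}.

Let $V_k\to E\to V_k^*$ and $V_k^*\to E'\to V_k$ be the exchange triangles of $T_{g,\bi}$, lifted to $\cM_g$. Applying $\Hom(V_l,-)$ gives $\la V_l,E'\ra-\la V_l,E\ra=-\delta_{kl}$. By Lemma \ref{ct}, $E'-E=\varepsilon_k$. So $T_{g,\bi}$ has the exchange matrix (\ref{eps}) for $Q$. By Lemma \ref{tight}, mutations at $\sigma$-orbits realize the mutations of the seed for $G$. The $g$-vectors and $F$-polynomials for $G$ are obtained by identifying the variables in each orbit.

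Fix an unfolded word $\bi$ for $\Delta^m$. Call {\it reachable} the cluster tilting objects obtained from $T_{1,\bi}$ by mutations at orbits, and also their summands. Reachable objects admit gradings, since approximations can be chosen homogeneous.

An element $\gamma\in\Gamma_{G,n}$ sends $T_{1,\bi}$ to a reachable object with the same folded exchange matrix. Extend $\gamma$ so that it commutes with mutations. A $\sigma$-orbit of reachable indecomposables is determined by its folded $g$-vector. So the results above give:

\begin{proposition}\label{act}
The group $\Gamma_{G,n}$ acts faithfully on the isomorphism classes of $\sigma$-stable reachable objects. It preserves direct sums, the sizes of orbits, indices, exchange triangles and $\dim\Ext^1$.
\end{proposition}

\paragraph{3.4 The homomorphism $\rho$.}
Take a word for a short interval. A {\it chain} is a sequence of segments $J_1\subset\dots\subset J_L=[1,L]$ with $|J_k|=k$. If $J_k=[p,q]$ arises by adding a position with the letter $s$, assign to it $V_s(g_{p-1},g_q)$. The sum of these objects is rigid by (\ref{proj}). The chain $J_k=[1,k]$ gives $T$.

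Any two chains are related by moves which replace $[p,q-1]$ by $[p+1,q]$, between $[p+1,q-1]$ and $[p,q]$. If $i_p\ne i_q$, the sum does not change. If $i_p=i_q=s$, the move exchanges the ends of the triangle
\begin{equation}\label{exch}
V_s(g_p,g_q)\lra V_s(g_{p-1},g_q)\oplus V_s(g_p,g_{q-1})\lra V_s(g_{p-1},g_{q-1}),
\end{equation}
given by the octahedral axiom. It does not split, since $V_s(g_{p-1},g_q)$ is indecomposable and differs from both ends. So the move is a mutation in $\cC$, provided the first sum is cluster tilting, and (\ref{exch}) is an exchange triangle. Moving whole blocks gives mutations at orbits.

Apply this to $\cM_g$, with a word $(s,\mathbf j)$, and to the chain which adds the first position last. By Lemma \ref{window}b, its sum in $\cC$ is the object $T$ of $\cM_{gb_s}$ for the word $(\mathbf j,s)$. If $g$ is admissible and $\bi$ starts with a word for $\Delta_O$, iterating leads from $T_{g,\bi}$ to $T_{g\Delta_O,\bi'}$, where $\bi'$ is the rotated word.

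A braid move $svs\to vsv$ changes one summand of $T_{g,\bi}$, so it is a mutation too. The unfolded braid moves of $G$ are compositions of mutations at orbits, by \cite[Theorem 3.5 and Section 3.7]{FG}.

So all $T_{g,\bi'}$ are reachable. The mutation sequences just described do not depend on $g$, and are equivariant for diagram automorphisms. Therefore
$$\rho(g\phi)\,T_{g',\bi'}=T_{g\phi(g'),\,\phi(\bi')},\qquad g,g'\in\B_{G,n},\quad\phi\in{\rm Out}(G),$$
with the summands matched by their positions, defines a homomorphism $\rho$. Here are three consequences.

\vskip 2mm
(i) One has $V_s(\Delta^na,\Delta^nc)\cong F^nV_s(a,c)$, and $F^n\cong K$ on ungraded objects. So $\rho(\Delta^n)=1$.

(ii) One has $T_{\Delta,\bi^*}\cong T_{1,\bi}[1]$, so shifts of reachable objects are reachable. A summand $U[1]$ of $T'[1]$ is characterized by having index $-[U]$ with respect to $T'$. So $\Gamma_{G,n}$ commutes with $[1]$ and preserves all $\dim\Hom(Z,Z'[j])$.

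(iii) One has $\nu V_s(a,c)\cong V_{s^*}(a^*,c^*)$. If $*\in\la\sigma\ra$, comparing indices shows that $\nu$ acts on reachable objects as the corresponding power of $\sigma$. If $n$ is odd, it acts as $[n]$.

\section{Spherical objects and the proof of Theorem \ref{main}}

{\bf 4.1 Models}.
A {\it spherical family} is a family of indecomposable reachable objects $Z_s$, $s\in Q$, such that $\theta Z_s\cong Z_{\theta s}$ for $\theta\in H$, and
\begin{equation}\label{table}
\dim\Hom_\cC(Z_s,Z_v[j])=\dim\Hom_\cD(S_s,S_v[j])\qquad\mbox{for }0\le j<n.
\end{equation}

\begin{proposition}\label{models}
Under the hypotheses of Theorem \ref{main}, there is a relation ``$Y\in\cD$ is a model of $Z\in\cC$'', invariant under $H$ and under $Y\mapsto K^{\pm1}Y$, with the following properties.

a) If $Y,Y'$ are models of $Z,Z'$, then for all $j$
$$\dim\Hom_\cC(Z',Z[j])=\sum_{k\in\Z}\dim\Hom_\cD(K^kY',Y[j]).$$

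b) If $g$ is admissible, each simple object of $\cH_g$ is a model of its image in $\cC$.

c) Each member of a spherical family has a model, unique up to powers of $K$.
\end{proposition}

The relation will be defined for graded objects. It is compatible with $\la1\ra$, so the gradings can be forgotten afterwards. By a) and b), the $S_s$ form a spherical family.

\begin{lemma}\label{recog}
Let $g$ be admissible, and let $X\in\cH_g$ have no summand projective in $\cM_g$. Suppose that $\dim\Hom_\cC(Z,S[j])=\dim\Hom_\cC(X,S[j])$ for all $j$ and all simple $S\in\cH_g$. Then $Z$ is the image of an object of $\cH_g$ with the same top and the same dimension vector as $X$.
\end{lemma}

{\bf Proof}. Represent $Z$ by $M\in\cM_g$ without projective summands. The groups $\Hom_\cD(M,S[j])$ vanish outside $0\le j\le n-1$. So the only possible differentials in the $t$-adic spectral sequence go from $j=n-1$ to $j=0$.

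They vanish. Otherwise a nonzero map $M\to S$ would factor through the projective $V$ with top $S$. By (\ref{proj}) some composition $V\to M\to V$ would be nonzero on the top, and $V$ would split off. Hence $\Hom_\cD(M,S[j])=\Hom_\cC(M,S[j])$ for $0\le j<n$, and the same is true for $X$.

By duality $\Hom_\cD(S,M[j])=0$ for $j<0$, so $M\in\cH_g$. The case $j=0$ gives the top, and the nondegenerate Euler form gives the dimension vector.

\paragraph{4.2 Proposition \ref{models} implies Theorem \ref{main}.}
Let $\gamma\in\Gamma_{G,n}$. For a $\sigma$-orbit $O$ put $S_O=\oplus_{s\in O}S_s$. It is reachable, being the first block of some $T_{1,\bi}$.

\vskip 2mm
{\it Step 1: a spherical family}. By Proposition \ref{act} and (ii), the objects $\gamma S_O$ have the same numbers of summands and the same Hom dimensions as the $S_O$. So the summands of each $\gamma S_O$ are mutually orthogonal. The $\Ext^1$ groups between different orbits form a $\sigma$-equivariant graph, with the same numbers of edges between orbits as $Q$. The quotient $Q/\sigma$ is a tree, so this graph is equivariantly isomorphic to $Q$. Using (iii), we can label the summands so that they form a spherical family $Z_s$.

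\vskip 2mm
{\it Step 2: choosing the models}. We choose models $Y_s$ such that $\theta Y_s\cong Y_{\theta s}$ for $\theta\in H$, and $\Ext^1(Y_s,Y_v)\ne0$ for adjacent $s,v$.

If $H$ fixes a vertex $s$, take any model $Y_s$. By c), $\theta Y_s\cong K^kY_s$, and comparing cohomological degrees gives $k=0$.

Otherwise $Q=A_{2r}$ and $n$ is odd. Let $s,s^*$ be the middle vertices and take any $Y_s$. By a), there is a unique $k$ with $\Ext^1(Y_s,K^k\nu Y_s)\ne0$. By duality $-k$ has the same property, so $k=0$. Put $Y_{s^*}=\nu Y_s$.

In both cases, a) and c) show that the condition on $\Ext^1$ determines the remaining $Y_v$ uniquely, moving along the tree. Uniqueness gives equivariance.

Put $Y=\oplus Y_s$. Then $KY\cong Y[n]$. By a) and (\ref{table}), $\Ext^\bullet(Y,Y)$ has the same total dimension as $\Ext^\bullet(\oplus S_s,\oplus S_s)$. The identities, their duals in degree two, and the classes of the edges exhaust this dimension. So the $Y_s$ have the Ext groups described in (D1).

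\vskip 2mm
{\it Step 3: the braid}. By (D4), $Y\in\cH_g$ for some $g\in\B$. The classes of the $Y_s$ are positive roots for this heart, and their Gram matrix is the Cartan matrix. So they form a base of the root system, necessarily the base of simple roots. Thus $Y_s\cong\T_gS_{\phi(s)}$ for a diagram automorphism $\phi$.

The heart $\cH_g$ is $H$-stable, so $g$ is admissible by (D3). Also $\phi$ commutes with $\sigma$, which for $\sigma\ne1$ forces $\phi\in\la\sigma\ra$. So $\phi$ defines an element of ${\rm Out}(G)$.

By b), the object $Z_s$ and the image of $Y_s$ have a common model. By a) and Lemma \ref{recog} they are isomorphic. Replacing $\gamma$ by $\rho(g\phi)^{-1}\gamma$, we may assume that $\gamma$ fixes every $S_O$.

\vskip 2mm
{\it Step 4: such a $\gamma$ is trivial}. Suppose that $\gamma$ fixes the orbits of simple objects of an admissible heart $\cH_g$. Let $O'$ be a $\sigma$-orbit and $J$ a $\sigma$-stable set of vertices disjoint from it. Let $X\in\cH_g$ be the largest module with top $\T_gS_{O'}$ and all other composition factors in $J$. If $X$ is reachable, Lemma \ref{recog} shows that $\gamma X$ is a quotient of $X$ of the same dimension. So $\gamma X\cong X$.

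For an $H$-orbit $O$, the orbits of simple objects of $\cH_{g\Delta_O}$ are either modules of this form, with $J=O$, or shifts of orbits of simple objects of $\cH_g$. So $\gamma$ fixes them too.

Choose a word $\bi$ for $\Delta^m$ which is a product of words for the $\Delta_O$. By induction, $\gamma$ fixes the orbits of all the objects $X_k$. Indeed, each of them is simple in an admissible heart, except for the middle letter of $\Delta_O=b_sb_{s^*}b_s$ in type $A_{2r}$. That one is a module of length two of the form above.

Now use the exchange triangles (\ref{exch}), summed over orbits. If $\gamma$ fixes both ends, it fixes the middle term. By induction on $q-p$ it fixes the orbits of all $V_s(g_{p-1},g_q)$. So it fixes each orbit of summands of $T_{1,\bi}$, and $\gamma=1$. Hence $\rho$ is surjective.

\vskip 2mm
{\it Step 5: the kernel}. Let $\rho(g\phi)=1$. Each simple object of $\cH_g$ is isomorphic in $\cC$ to some $S_v$. By b) and c), it is a simple object of $\cH$ shifted by a multiple of $n$. Adjacent simple objects have nonzero $\Ext^1$, so all these shifts are equal. Thus $\cH_g=\cH[kn]$, and $g=\Delta^{kn}$ by (D3). By (i), $\rho(\phi)=1$. So $\phi$ fixes every $S_O$, and is trivial in ${\rm Out}(G)$. This proves the theorem, granted the proposition.

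\paragraph{4.3 Weights.}
In the rest of the paper objects and morphisms are graded. Let $Z$ be a member of a spherical family. Let $\theta$ be a graded autoequivalence of finite order which permutes the ungraded family as an element of $H$ does. In type $A_{2r}$ we assume that $\theta$ is $1$ or $\nu$. In the applications $\theta$ and $\nu$ generate a finite group.

\begin{lemma}\label{weights}
If $\Hom(\theta Z\la d\ra,Z[j])\ne0$, then either $d\equiv-1$ or $-2$ modulo $h$, or $(j,d)=(kn,-kmh)$ for some $k$. In the latter case this space is spanned by an isomorphism.
\end{lemma}

{\bf Proof}. Using $K\cong{\rm id}$, reduce to $0\le j<n$. Then $j\le2$ by (\ref{table}), and the ungraded Hom space is a line. If $j=0$, it is spanned by an isomorphism. Since $\theta$ has finite order, and $Z\la i\ra\not\cong Z$ for $i\ne0$ by Hom-finiteness, we get $d=0$. If $j=2$, Serre duality gives $d=-2$. If $j=1$, then $Q=A_{2r}$ and $\theta=\nu$. The line is then Serre dual to itself, so $d=-d-2$.

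\section{Proof of Proposition \ref{models} for $n\ge4$}

{\bf 5.1 The definition}.
Put $e=1$ if $*\in H$, and $e=2$ otherwise. In cases a) and b) of Theorem \ref{main}, the number $e$ divides $m$, and
$$m\ge2e.$$
We only use the bidegrees $(j,f)$ with $f\in e\Z$. Write $H(Z',Z)$ for the cohomology of $\bH(Z',Z)$. For $Y\in{\rm per}\,\Lambda$ put $H^{j,f}(Y,Y)=\Hom(F^fY,Y[j])$. A bar denotes reduction modulo $z^e$. Since $z$ is injective, there is an exact sequence
\begin{equation}\label{bock}
0\lra\bH\stackrel{z^e}{\lra}\bH\lra\bar\bH\lra0 .
\end{equation}
The reduction $\bar Z$ of a curved complex has square zero differential. The Hom complexes of $\bar\cP$ lie in the degrees $[-e,0]$ and have finite dimensional graded pieces. So series become Laurent polynomials after reduction.

We say that $Y\in\cD$ is a {\it model} of $Z$ if

\vskip 1mm
(1) $z^e$ is null-homotopic on $Z$;

(2) $H(Y,Y)=\C\cdot{\rm id}$;

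(3) $\bar Z$ is homotopy equivalent to the periodic complex $\bar Y[t^{\pm1}]$.

\paragraph{5.2 Parts a) and b).}
Let $z^e=[D,\alpha]$ on $Z$. Then $\bar\alpha$ defines a class $\xi\in\bar H^{-1,e}(Z,Z)$. For $\varphi\in H(Z',Z)$, the connecting map of (\ref{bock}) sends $\xi\bar\varphi$ to $\varphi$. Hence
$$\bar H(Z',Z)=H(Z',Z)\oplus\xi H(Z',Z).$$
The same holds for $Y$, with a class $\xi_Y$. By (2), $\bar H(Y,Y)=\C\oplus\C\xi_Y$, so $\xi_Y^2=0$. By (3), the space $\bar H^{-1,e}(Z,Z)$ is a line, so $\xi$ and $\xi_Y$ are proportional.

Therefore, up to the shift by $(-1,e)$, the space $H(Z',Z)$ is the image of $\xi$ on $\bar H(Z',Z)$. The analogous statement holds for $H(Y',Y)$. By (3) we get $H(Z',Z)\cong H(Y',Y)[t^{\pm1}]$. Summing over the grading shifts of $Z'$ gives a).

Let $Y=\T_gS_s$ with $g$ admissible. For $f\in e\Z$ we have $F^fY\cong\T_g(\nu^fS_s)\la fh\ra[f]$. The extensions between simple modules have weights $0,-1,-2$, and $h\ge3$. This gives (2).

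By (2), there is no obstruction to constructing a series
$$D_\tau=D_0+\tau\alpha_1+\tau^2\alpha_2+\cdots,\qquad D_\tau^2=\tau z^e,$$
where $\tau$ is a central variable of bidegree $(2,-e)$. Substitute $\tau=tz^{m-e}$. The result is a curved structure on $Y$, so by Lemma \ref{window} it is the image of $Y$ in $\cC$. It satisfies (3) since $m-e\ge e$. It satisfies (1) since $[D_\tau,\partial_\tau D_\tau]=z^e$. This proves b).

\paragraph{5.3 Part c).}
Let $Z=(p,D)$ belong to a spherical family. By Lemma \ref{weights},
$$H(Z,Z)=\C[t^{\pm1}].$$
So $z^e=[D,\alpha]$ for some $\alpha$, and $\bar H(Z,Z)$ is free over $\C[t^{\pm1}]$ with the basis $1,\xi$.

\vskip 2mm
{\it Unrolling $\bar Z$}. Differentiating $D^2=tz^m$ gives $[D,t\partial_tD]=tz^m$. So $t\partial_tD-tz^{m-e}\alpha$ is a cycle of bidegree $(1,0)$. Hence it equals $[D,E]$ for some $E$. Since $m-e\ge e$, the operator
$$\nabla=t\partial_t+E$$
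commutes with the differential of the dg module $\bar p[t^{\pm1}]$. It preserves the graded pieces, which are finite dimensional. So the module is the sum of the generalized eigenspaces of $\nabla$.

Multiplication by $t$ raises the eigenvalues by one. Let $N$ be the sum of the eigenspaces over a set of representatives of $\C/\Z$. Then $\bar Z=N[t^{\pm1}]$. Forgetting the differential, $N$ is finitely generated and projective. The objects of $\bar\cP$ have local endomorphism rings in degree zero, and $\bar\cP$ has no positive degrees. So $N$ is a finite twisted complex over $\bar\cP$. Its bigraded endomorphism cohomology has a basis consisting of $1$ and one class of bidegree
\begin{equation}\label{odd}
(2k-1,\ e-mk)\quad\mbox{for some }k.
\end{equation}

{\it Lifting $N$}. The obstructions to lifting $N$ from $\cP/z^{ie}$ to $\cP/z^{(i+1)e}$ lie in this cohomology, in the degree $j=2$. So they vanish. The process stops, because a given power of $z$ cannot divide entries of arbitrarily high degree. We get $Y\in{\rm per}\,\Lambda$ with $\bar Y=N$.

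The $\C[z^e]$-module $H(Y,Y)$ vanishes for $f\ll0$. The kernel and the cokernel of $z^e$ on it have total dimension two. So it is either free of rank two, or equal to $\C[z^e]/(z^{ie})$ for some $i\geq1$.

In the first case invert $z$. The total object of $Y$ in ${\cal T}$ then has a two-dimensional graded Ext algebra, one-dimensional in degree zero. This is impossible: such an object is indecomposable, and the $M_s$ have no graded self-extensions.

In the second case the kernel of $z^e$ contributes a class of bidegree $(-1,ie)$ for $N$. Comparing with (\ref{odd}) gives $k=0$ and $i=1$. So (2) holds. Moreover $Y$ is a summand of the cone of $z^e$, so $Y\in\cD$. Thus $Y$ is a model of $Z$.

\vskip 2mm
{\it Uniqueness}. For any model, $\bar Y$ has endomorphism ring $\C$. So (3) determines $\bar Y$ up to a power of $K$, by the Krull--Schmidt property. As a $\Lambda$-module, $\bar Y\cong Y\oplus F^eY[1]$, and this determines $Y$. The proposition is proved for $n\ge4$.

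\section{Triples of flags of types $G_2$, $F_4$, $E_6$ and $E_8$}

Here $m=1$, and $Q$ is $D_4$, $E_6$ or $E_8$. The Shamash resolution $\oplus_{k\ge0}K^kp\otimes_\Lambda\Pi$ identifies $\cC^+$ with $D^b({\rm mod}\,\Pi)$. Indeed, it is quasi-isomorphic to $p$ over $\Lambda$, so the Hom complexes agree, and the simple modules generate. Under this identification $t$ has perfect cone, $\cC$ is the stable category of $\Pi$, and $\cC^+\to\cD$ is restriction. The role of $z^e$ is now played by an element of $\Pi$.

\paragraph{6.1 An element of square zero.}
In these three types $f=y^3+f_0(x,w)$, and we take $\sigma$ to rescale a coordinate. Let $\psi$ be the twist by $y\mapsto\omega y$, where $\omega$ is a primitive cube root of unity. Put $d=\deg y=2h/3$ and $R=\Sigma^{-1}\psi^{-1}\la-d\ra$. This is an automorphism of $\cP$, and $R^3[3]=K$.

The functor $R\la-h/3\ra$ has finite order. It permutes the vertices by $*$ in types $E_6$ and $E_8$, and by a power of $\sigma$ in type $D_4$. In each case this is an element of $H$. As in (iii) of Section 3.4, it acts on ungraded reachable objects by that element.

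\begin{lemma}\label{u}
There is a natural transformation $u:R\to{\rm id}$ of graded $\Pi$-modules such that $R^2P\to RP\to P$ is exact for all projective $P$. Moreover $R(u)=\zeta\,uR$, where $\zeta$ has order three or six.
\end{lemma}

{\bf Proof}. A maximal Cohen--Macaulay ${\cal O}$-module $X$ is free over $\C[x,w]$. So ${\cal O}\otimes_{\C[x,w]}X$ is free over ${\cal O}$. The factorization $y'^3-y^3=\prod_i(y'-\omega^iy)$ filters it functorially, with the quotients $X$, $\psi X\la d\ra$, $\psi^2X\la2d\ra$.

The class of the upper extension is a natural stable map $u:X\to R^{-1}X$. The lower extension is the upper one for $\psi X$, up to a nonzero scalar, and its middle term is a syzygy of $X$. So two consecutive maps $u$ are, up to scalars, consecutive maps of a distinguished triangle. Applying the Yoneda functor gives the exactness.

The functor $\psi$ rescales the generator $y'-y$ by $\omega^{\pm1}$, and $\Sigma$ contributes at most a sign. This gives the last claim.

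\vskip 2mm
Put $\bar\Pi=\Pi/u\Pi$. For a complex $Y$, the object $Y\otimes^L_\Pi\bar\Pi$ is the total complex of $\cdots\to R^2Y\to RY\to Y$. Call $Y\in\cC^+$ {\it small} if $Y\to Y\otimes^L_\Pi\bar\Pi$ is a split monomorphism. Equivalently, $Y$ is a retract of a complex of $\bar\Pi$-modules. A {\it model} of $Z$ is the restriction to $\Lambda$ of an indecomposable small complex isomorphic to $Z$ in $\cC$.

\paragraph{6.2 Parts a) and b).}
Let $N'\to P\to N$ be morphisms in the derived category, where $N,N'$ are complexes of $\bar\Pi$-modules and $P$ is a bounded complex of projectives. Since $\Pi$ is self-injective, both are chain maps. The first lands in $\ker u=uP$, and the second kills $uP$. So the composition is zero.

Hence no nonzero map between small complexes factors through a perfect complex. Therefore the sum of all Hom spaces in $\cC^+$ between two small complexes is free over $\C[t]$. Modulo $t$ it is the corresponding sum in $\cD$, and inverting $t$ gives the one in $\cC$. This proves a).

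Let $Y\in\cC^+$ extend a simple object of an admissible heart. The fiber of $Y\to Y\otimes^L_\Pi\bar\Pi$ is filtered by the $R^iY[i-1]$, $i\ge1$. None of them has a nonzero map to $Y$ in $\cC^+$. Indeed, the $t$-adic spectral sequence involves only extensions of negative degree in that heart, and $\Hom_\cD(RY,Y)$. The latter vanishes, since $RY$ and $Y$ are simple objects in different weights. So $Y$ is small, which proves b).

\paragraph{6.3 Part c).}
Let $Z$ belong to a spherical family. Since $h/3$ is $2$, $4$ or $10$, Lemma \ref{weights} gives
\begin{equation}\label{van}
\Hom(R^{3k+1}Z,Z[j])=0,\qquad \Hom(R^{3k}Z,Z[j])=\left\{\begin{array}{ll}\C,&j=-3k,\\0,&\mbox{otherwise.}\end{array}\right.
\end{equation}

Let $(\bp,D)$ be a minimal complete resolution of $Z$. Consider the dg algebra $A=\oplus_iA_i$, where $A_i=\Hom^\bullet(R^i\bp,\bp)$. Its cohomology consists of the groups $\Hom(R^iZ,Z[j])$. For $v\in A_i$ one has $vu=\zeta^iuv$.

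The isomorphism $KZ\cong Z$ gives an invertible cycle $\lambda\in A_3^{-3}$. Its square commutes with $u$. Let $A^\circ$ be the centralizer of $\lambda^2$; we call its elements periodic. There is an exact sequence
$$0\lra A^\circ\lra A\stackrel{{\rm Ad}\,\lambda^2-1}{\lra}A\lra0 .$$
Let $E_0$ act on $\bp^j$ by $\lfloor j/6\rfloor$, and put $\epsilon=[D,E_0]\in A^\circ$. On periodic cycles, the connecting map is multiplication by $\pm\epsilon$. By (\ref{van}), $u=[D,\alpha]$ for a periodic $\alpha$, and $H^{1-3k}(A^\circ_{3k})$ is spanned by $\epsilon\lambda^k$.

\vskip 2mm
{\it The class $\epsilon$ is divisible by $u$}. On $\bar H=H(A^\circ/uA^\circ)$ define an operator $\delta$ by $[D,v]=u\,\delta v$. By Lemma \ref{u}, it is the connecting map of the sequence
$$0\lra A^\circ/uA^\circ\stackrel{u}{\lra}A^\circ\lra A^\circ/uA^\circ\lra0.$$
We have $\delta1=0$, and $1\ne0$ in $\bar H$ by minimality. The space $\bar H$ is periodic under $\lambda^2$ and finite dimensional in each bidegree. So there is a largest $l$ such that $1=\delta^lb$ for some $b\in\bar H_l^{-l}$.

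With $q=-\zeta$ one has $\delta(\alpha v)=v+q\alpha\,\delta v$. Hence
$$\delta^{l+1}(\alpha b)=1+q+\dots+q^l.$$
This is zero by maximality, so $l+1=3k$. Again by maximality, $b$ is not in the image of $\delta$. So $ub$ is a nonzero class in $H^{1-3k}(A^\circ_{3k})$. Therefore $\epsilon$ is periodically homotopic to a multiple of $u$.

\vskip 2mm
{\it Unrolling $\bp/u\bp$}. It follows that $\epsilon\equiv[D,E_1]$ modulo $u$, with $E_1$ periodic. So $E_0-E_1$ is a chain endomorphism of $\bp/u\bp$, and $\lambda^2$ shifts its eigenvalues by one. As in Section 5.3,
$$\bp/u\bp\cong\bigoplus_{k\in\Z}R^{6k}N[6k],$$
where $N$ is a bounded complex of projective $\bar\Pi$-modules.

The projection $\pi:\bp\to N$ is a morphism $Z\to N$ in $\cC$. We claim that it is a split monomorphism. Let $\kappa:Z\la-2\ra[-2]\to Z$ be the Serre dual of the identity. By naturality of $t$, it is fixed by ${\rm Ad}\,\lambda^2$. So it has a periodic representative, and $\epsilon\kappa$ is not periodically null-homotopic.

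If $\pi$ does not split, then $\pi\kappa=0$ by Serre duality. Extend a null-homotopy periodically. We find that $\kappa$ is periodically homotopic to a multiple of $u$. The same is true for $\epsilon$, and $u^2=0$. So $\epsilon\kappa$ is periodically null-homotopic, a contradiction.

\vskip 2mm
{\it The model}. Thus some indecomposable summand $Y$ of $N$ in $\cC^+$ has $Z$ as a summand in $\cC$. This $Y$ is small. To see that $Y\cong Z$ in $\cC$, let $\beta(X)$ be the number of indecomposable summands in three consecutive terms of a minimal complete resolution of $X$. It is additive on sums, subadditive on triangles, and invariant under $R$ and $[1]$.

The complex $N$ has $2\beta(Z)$ indecomposable terms. Each has $\beta=3$, by Lemma \ref{u}. So $\beta(N)\le6\beta(Z)$.

On the other hand $\bp$ is acyclic, so $\bp/u\bp\cong R(\bp/u\bp)[1]$ in the derived category of $\Pi$. So all the $R^iY[i]$ are summands of $\bp/u\bp$. They are pairwise non-isomorphic, and $N$ contains one of them for each residue of $i$ modulo six. Hence $6\beta(Y)\le\beta(N)\le6\beta(Z)$, and $Y\cong Z$ in $\cC$.

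\vskip 2mm
{\it Uniqueness}. Let $Y$ be any indecomposable small complex isomorphic to $Z$ in $\cC$. The splitting gives $Y\otimes^L_\Pi\bar\Pi\cong Y\oplus R(Y\otimes^L_\Pi\bar\Pi)[1]$. So the indecomposable summands of this complex are the $R^iY[i]$, $i\ge0$. In very negative degrees it agrees with $\bp/u\bp$, which depends only on $Z$. By the Krull--Schmidt property, any other such complex is isomorphic to some $R^iY[i]$.

Then $R^iZ[i]\cong Z$, and also $R^{-i}Z[-i]\cong Z$. So $3$ divides $i$ by (\ref{van}), and $R^i[i]$ is a power of $K$. This completes the proof of Proposition \ref{models}, and with it the proof of Theorem \ref{main}.

\end{document}
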